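# Constant-factor approximation of Euler genus and vertex planarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give constant-factor approximation algorithms, on general graphs, for two basic measures of non-planarity. A deterministic polynomial-time algorithm embeds any graph of Euler genus $g$ in a surface of Euler genus $O(g)$. A zero-error randomized algorithm finds, in expected polynomial time, a set of $O(\mathrm{OPT})$ vertices whose deletion makes a given graph planar. The best previous polynomial-time ratios were polynomial in the optimum. In contrast, we show that orientable genus is as hard to approximate as Min-UnCut.

## 1. Introduction

Let $\mathrm{eg}(G)$ be the Euler genus of a graph $G$. Let $\mathrm{vp}(G)$ be the least size of a *planarizing set*, that is, a vertex set $S$ such that $G-S$ is planar.

Golovach, van 't Hof and Paulusma [11] proved that making a graph planar by $k$ edge contractions is fixed-parameter tractable. Their algorithm starts by computing a planarizing set. Their question about other minor-closed target classes has since been answered; see [19]. Both $\mathrm{vp}$ and $\mathrm{eg}$ can be computed in linear time when their value is bounded [12, 17]. It has remained open whether they can be approximated well in polynomial time when their value is unbounded.

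### Best previous results

**Euler genus.** Kawarabayashi and Sidiropoulos [14] embed an $n$-vertex graph of Euler genus $g$ in a surface of Euler genus $O(g^{256}\log^{189}n)$. They deduce approximation ratios $g^{O(1)}$ and $O(n^{1-\alpha})$ for some $\alpha>0$. For bounded degree, Chekuri and Sidiropoulos [6] had obtained the ratio $(g\log n)^{O(1)}$. Both papers leave open whether a constant ratio is possible.

**Vertex planarization.** Kawarabayashi and Sidiropoulos [15] gave randomized algorithms with ratio $O(n^\varepsilon)$ in polynomial time, and with polylogarithmic ratio in quasi-polynomial time. Jansen and Włodarczyk [13] improved these ratios to $O(\mathrm{OPT}^\varepsilon)$ and $O(\log^{32}\mathrm{OPT})$, respectively. They describe constant-factor approximation as a major open problem.

Vertex deletion to a minor-closed class has a constant-factor approximation when the class excludes a planar graph [10]. As recalled in [13], no such result was known for any proper minor-closed class containing all planar graphs.

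### New results

Write $\beta(K)$ for the cycle rank of $K$, the least number of edges whose deletion leaves a forest.

**Theorem 1.** There are an absolute constant $c$ and a deterministic polynomial-time algorithm with the following property. Given a graph $G$, it outputs an embedding of $G$ in a surface of Euler genus $\gamma$, and a subgraph $K\subseteq G$, such that
$$\gamma\le c\cdot\mathrm{eg}(K)\qquad\text{and}\qquad \beta(K)\le c\cdot\mathrm{eg}(K).$$
In particular, $\gamma\le c\cdot \mathrm{eg}(G)$.

**Theorem 2.** There is a randomized algorithm, running in expected polynomial time, that always outputs a planarizing set of size $O(\mathrm{vp}(G))$.

Min-UnCut asks for the fewest edges whose deletion makes a graph bipartite.

**Theorem 3.** A polynomial-time $\alpha$-approximation for the orientable genus of graphs of maximum degree four gives a polynomial-time $8\alpha$-approximation for Min-UnCut.

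Approximating Min-UnCut within any constant is NP-hard under the Unique Games Conjecture [16], and unconditionally according to the recent preprint [20]. Theorem 3 transfers both statements to orientable genus.

Theorem 1 also approximates non-orientable genus within a constant, since that parameter lies between $\mathrm{eg}(G)$ and $\mathrm{eg}(G)+1$. Theorem 2 gives an $O(d)$-approximation for planarization by edge deletion in graphs of maximum degree $d$: delete all edges at the chosen vertices. Our constants are very large, and we do not optimize them.

### Method and credit

The genus algorithm greedily merges adjacent connected vertex sets, as long as certain local contractions of the graph remain planar. The key fact is that independently chosen embeddings of these local graphs can always be made compatible (Section 3). When no merge is possible, the remaining structure certifies large genus (Sections 4 and 5).

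For planarization, the sparse certificates $K$ let us delete $O(\mathrm{OPT})$ vertices and reach Euler genus $O(\mathrm{OPT})$ (Section 6). We then round a fractional solution by repeatedly using one planarizing set to build another of about half the size (Section 7).

We borrow several ideas:

- local contracted graphs, as in clustered planarity [4];
- Kotzig's idea of looking for edges of small degree sum;
- local ratio with degree weights [2], and the related sampling argument of [10];
- repeated contraction of heavy stars [7];
- multiplicative reweighting [5].

Low-diameter decompositions of nearly planar graphs were previously studied in [3].

## 2. Preliminaries

Graphs are simple unless called multigraphs. A surface is closed and connected, and its Euler genus is $2-\chi$. Embeddings are represented by rotation systems with edge signatures. For a vector $x$ indexed by vertices, put $x(S)=\sum_{v\in S}x_v$.

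We use the following known facts. See [18] for (F1), (F2) and general background.

**(F1)** Euler genus is minor-monotone and additive over blocks. Adding an edge increases it by at most two.

**(F2)** An $n$-vertex graph of Euler genus at most $g$ has at most $3(n+g)$ edges, and at most $2(n+g)$ if it is bipartite. Consequently, if it is bipartite with sides $P,R$ and every vertex of $R$ has degree at least three, it has at most $6(|P|+g)$ edges. Every planar graph is a union of three forests.

**(F3) SPQR trees [8].** A 2-connected loopless planar multigraph with at least three vertices has an SPQR tree, computable in polynomial time.

- Each node has a *skeleton*, which is a cycle, a bundle of parallel edges, or a 3-connected graph. Except for bundles, skeletons have a unique planar embedding up to reflection.
- Each tree edge corresponds to twin virtual edges $uv$ in two adjacent skeletons. It splits the real edges into two nonempty sets whose only common vertices are $u,v$.
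- The nodes whose skeletons contain a given vertex form a subtree.
- Planar rotation systems of the graph correspond to independent choices of planar rotation systems of the skeletons. The rotation at $v$ is obtained by splicing the rotations at $v$ in the skeletons containing $v$.

**(F4) Face-width [21, 22].** Suppose a connected planar graph is cellularly embedded in a surface other than the sphere. Then some noncontractible simple closed curve meets the graph in at most two points, which are vertices.

**(F5) Strong padded partitions [1, 9].** There is an absolute constant $b$ with the following property. Given a planar graph with positive edge lengths and $\varepsilon>0$, one can sample in polynomial time a partition of its vertices into *clusters* such that:

- each cluster induces a connected subgraph of diameter at most $\varepsilon$, measured inside that subgraph;
- for every $v$ and $r\ge0$, the closed ball of radius $r$ about $v$ fails to lie in one cluster with probability at most $br/\varepsilon$.

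The sources state the last bound for $r/\varepsilon$ below an absolute constant. Increasing $b$ makes it trivial for larger $r$.

## 3. Gluing planar pieces

**Lemma 4.** Let $H$ be a connected loopless planar multigraph. Let $T$ be an independent set such that $H-T$ is nonempty and connected. For each $t\in T$, let a planar embedding $\Pi_t$ of $H$ be given. In polynomial time one can find a single planar embedding whose rotation at each $t\in T$ equals that of $\Pi_t$, up to reversal.

*Proof.* Every vertex of $T$ has a neighbour in $H-T$, so $H-T'$ is connected for every $T'\subseteq T$. In particular, all edges at a vertex of $T$ lie in one block. Planar embeddings of blocks can always be combined, so we treat each block separately.

A block with at most two vertices contains at most one vertex of $T$, and there is nothing to prove. Consider a larger block $B$. A path of $H$ between two vertices of $B$ stays in $B$, so no pair of vertices of $T$ separates $B$.

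For $t\in T\cap V(B)$, let $\mathcal T_t$ be the subtree of the SPQR tree formed by the skeletons containing $t$. These subtrees are pairwise edge-disjoint. Indeed, a common edge of $\mathcal T_t$ and $\mathcal T_{t'}$ would split $B$ along $\{t,t'\}$. Since $tt'$ is not an edge, each side would contain another vertex, and $\{t,t'\}$ would separate $B$. For the same reason, no bundle skeleton contains two vertices of $T$: all its edges would be virtual.

Root the SPQR tree and embed the skeletons from the root down. At a node $\mu$, at most one subtree $\mathcal T_t$ contains both $\mu$ and its parent. If there is one, embed the skeleton of $\mu$ as in $\Pi_t$. Otherwise do this for an arbitrary vertex $t\in T$ in the skeleton. If the skeleton has no vertex of $T$, choose any planar embedding.

Suppose the skeleton contains another vertex $t'\in T$. Then $\mu$ is the top node of $\mathcal T_{t'}$, so $\Pi_{t'}$ has not yet been used. The skeleton is not a bundle, so its embedding is unique up to reflection. Replace $\Pi_{t'}$ by its reflection if necessary to make it agree at $\mu$.

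At the end, every skeleton containing $t$ is embedded as in the possibly reflected $\Pi_t$. The result follows from (F3). ∎

Let $\mathcal P$ be a partition of $V(G)$ into connected *parts*. Its *quotient* $M$ is the simple graph obtained by contracting each part.

Let $I$ consist of one part or of two adjacent parts. Define a multigraph $H_I$ as follows. Keep the vertices in the members of $I$ and all edges incident with them. For each other part $B$ reached by these edges, identify their ends in $B$ to one vertex $t_B$, keeping parallel edges. We write $H_A$ and $H_{A,B}$ for the two cases.

Call $\mathcal P$ *locally planar* if $H_I$ is planar whenever $I$ consists of one non-singleton part or two adjacent non-singleton parts. If $A$ is a singleton, $H_A$ is a star with parallel edges. It is planar, and any rotation at any $t_B$ can be realized.

**Proposition 5.** Given a locally planar partition with quotient $M$, one can embed $G$ in polynomial time in a surface of Euler genus at most $2|E(M)|$.

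*Proof.* For adjacent parts $A,B$, let $E(A,B)$ be the set of edges between them. We first choose a cyclic order $\rho_{AB}$ of $E(A,B)$, up to reversal. It must occur at $t_B$ in some planar embedding of $H_A$, and at $t_A$ in some planar embedding of $H_B$.

If one part, say $A$, is a singleton, take the order from any planar embedding of $H_B$.

Otherwise, embed $H_{A,B}$ in the sphere. Contracting a spanning tree of $G[B]$ and deleting the unneeded edges and vertices gives an embedding of $H_A$. Symmetrically we obtain an embedding of $H_B$. Performing both contractions gives two vertices joined by the edges $E(A,B)$. On the sphere, the orders of these edges at their two ends are reverses of each other. This provides $\rho_{AB}$.

For each part $A$, apply Lemma 4 to $H_A$, with $T$ the set of its vertices $t_B$. We obtain one embedding of $H_A$ in a sphere that realizes all the orders $\rho_{AB}$, up to reversal.

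Remove a small open disc around each $t_B$ in each sphere. For every edge $AB$ of $M$, identify the two corresponding boundary circles so that the two crossing points of each edge of $E(A,B)$ coincide. This is possible because their cyclic orders agree up to reversal. The result is a drawing of $G$ without crossings.

A component of $M$ with $p$ vertices and $q$ edges yields a closed surface with Euler characteristic $2p-2q$. Its Euler genus is $2(q-p+1)\le2q$. Take the connected sum over all components. ∎

The identifications may force the surface to be non-orientable. Theorem 3 explains why this freedom matters.

## 4. Counting bridges

For $X\subseteq V(G)$, an *$X$-bridge* consists of a component of $G-X$, called its *interior*, together with its edges to $X$. The ends of these edges in $X$ are its *attachments*. Edges inside $X$ are not counted as bridges.

A bridge is *removable* if it is planar and has at most one attachment, or if it has exactly two attachments and is planar after they are joined by an edge.

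**Lemma 6.** At most $6|X|+7\,\mathrm{eg}(G)$ of the $X$-bridges are non-removable.

*Proof.* Embed $G$ in a surface of Euler genus $g=\mathrm{eg}(G)$. A non-removable bridge with at most one attachment contains a non-planar block of $G$. By (F1), there are at most $g$ of these.

Let $N$ count the other non-removable bridges. We show that $N\le6(|X|+g)$, and we may assume $N\ge3$. In each of these bridges choose a path through the interior between two distinct attachments. Regard the paths as the edges of a loopless multigraph $Q$ on $X$, drawn in the surface.

A *digon* is a face of $Q$ that is an open disc with two edge sides. Since $N\ge3$, a digon is bounded by two distinct parallel edges, and two digons cannot share both edges.

Suppose an edge $f$ has digons on both sides. Their closures form a closed disc bounded by two other edges $f',f''$. This disc meets $X$ only in the ends of $f$. The interior of the bridge containing $f$ is connected and avoids $f'\cup f''$, so the whole bridge lies in the disc. It thus has exactly two attachments, and $f'$ shows that it is removable. This is a contradiction.

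Let each disc face distribute one unit equally among its edge sides. Every edge receives at most $1/2+1/3$, so there are at most $5N/6$ disc faces. All other faces have nonpositive Euler characteristic. Hence
$$2-g\le |X|-N+5N/6,$$
which gives $N\le6(|X|+g)$. ∎

For non-planar bridges with few attachments, random sampling removes the term $|X|$.

**Lemma 7.** Let $d\ge1$ be an integer. If $G$ has $N$ non-planar $X$-bridges, each with at most $d$ attachments, then $N\le14\cdot2^{48d}\,\mathrm{eg}(G)$.

*Proof.* Let $d_v$ be the number of these bridges attached to $v$, and consider only vertices with $d_v>0$. Then $\sum_vd_v\le dN$.

Let $p$ range over $2^{-1},\dots,2^{-48d}$. Summing two geometric series gives
$$\sum_p\min\{pd_v,\,1/(pd_v)\}\le4$$
for each $v$. By averaging, some $p$ satisfies
$$\sum_vd_v\min\{pd_v,\,1/(pd_v)\}\le N/12.$$

Keep each of the $N$ bridges independently with probability $p$. Let $X'$ be the set of vertices attached to at least two kept bridges. Then
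$$\mathbb E|X'|\le\sum_v\min\{(pd_v)^2,1\}\le pN/12.$$

In their union, the kept bridges are distinct non-planar $X'$-bridges; unshared attachments simply join the interiors. Applying Lemma 6 and taking expectations gives $pN\le pN/2+7\,\mathrm{eg}(G)$. ∎

We also need a way to *thin* a bridge $U$ with at most $d$ attachments. Suppose that either

1. $U$ is non-planar; or
2. $U$ is planar with exactly two attachments $u,v$, and $U+uv$ is non-planar.

Find a Kuratowski subgraph $J$ of $U$ or $U+uv$, respectively. Keep $J\cap U$ and all interior vertices. Then add interior edges, without creating new cycles inside the interior, until the interior is connected.

The thinned bridge retains property 1 or 2. Since $\beta(J)\le6$ and $J$ has maximum degree at most four, deleting at most $6+4d$ edges leaves only a spanning tree of the interior. Therefore:

$$\text{a union of $N$ thinned $X$-bridges has cycle rank at most }(6+4d)N. \tag{1}$$

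## 5. Proof of Theorem 1

If $G$ is planar, output a planar embedding and the empty subgraph. Assume from now on that $G$ is non-planar.

### Preprocessing

While some set of at most two vertices has a removable bridge, delete the interior of that bridge. If it had two attachments, join them by an edge unless they are already adjacent.

The original graph contains a subdivision of the resulting graph. Conversely, an embedding of the resulting graph extends to the original graph in the same surface: draw each removed bridge in a small disc, beside the corresponding edge or vertex if it has attachments. Subdivision preserves both $\mathrm{eg}$ and $\beta$.

We may therefore assume that $G$ has no removable $X$-bridge for any $X$.

### The algorithm

Put $\Delta=400$. Call a partition *admissible* if it is locally planar and every part of degree greater than $\Delta$ in the quotient is a singleton.

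> Start with the partition into singletons, which is admissible. While two adjacent parts can be merged to give an admissible partition, merge them. Then apply Proposition 5.

This takes polynomially many planarity tests. Let $\mathcal P$ be the final partition, $M$ its quotient, and $e=|E(M)|$. The embedding has Euler genus at most $2e$. It suffices to construct $K\subseteq G$ with
$$\beta(K)=O(e)\qquad\text{and}\qquad\mathrm{eg}(K)=\Omega(e). \tag{2}$$

### Why a merge fails

Degrees of parts are taken in $M$. A *hub* is a part of degree greater than $400$. Hubs are singletons, and we identify them with a set $X$ of vertices of $G$. An edge $AB$ of $M$ is *light* if neither end is a hub and $\deg A+\deg B\le402$.

For a light edge $f=AB$, let $W_f$ be the set of parts at distance at most three from $\{A,B\}$ in $M-X$. Let $U_f$ be the subgraph of $G$ induced by the union of these parts, together with all edges from this union to $X$.

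**Claim.** For every light edge $f$, the graph $U_f$ is non-planar.

*Proof.* Merge $A$ and $B$ into a part $D$, obtaining a partition $\mathcal P'$. The degree of $D$ is at most $400$, and no other degree increases. Since the merge was not allowed, $\mathcal P'$ is not locally planar.

Thus one of its local graphs $H'_I$ is non-planar, where $I$ consists of one non-singleton part or two adjacent non-singleton parts. Some member of $I$ equals $D$ or is adjacent to $D$, since otherwise $H'_I=H_I$ would be planar.

No member of $I$ is a hub. Hence each member other than $D$ is within distance two of $\{A,B\}$ in $M-X$. Each neighbour of a member is therefore $D$, a part in $W_f$, or a hub. Every edge of $H'_I$ has an end in a member of $I$. It follows that $H'_I$ is a minor of $U_f$. ∎

### Counting the edges of the quotient

Call a part *heavy* if its degree exceeds $200$, and *small* otherwise. If $h$ is the number of heavy parts, then
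$$|X|\le h\le e/100.$$

Let $L$ be the number of light edges. At most $400L$ edges are incident with small parts that are ends of light edges.

Every other small part has only heavy neighbours, because an edge between small parts is light. Split these other small parts into $R_2$, those of degree at most two, and $R_3$, the rest. All neighbours of a part in $R_2$ are hubs, since otherwise it would be an end of a light edge.

By (F2), at most $3(h+\mathrm{eg}(M))$ edges join heavy parts, and at most $6(h+\mathrm{eg}(M))$ edges are incident with $R_3$. Therefore
$$e\le400L+2|R_2|+9\bigl(h+\mathrm{eg}(M)\bigr). \tag{3}$$

**Case 1: $L\ge e/1200$.** The graph $M-X$ has maximum degree at most $\Delta$. So each $W_f$ has at most $4\Delta^3$ parts and intersects at most $4\Delta^7$ of the sets $W_{f'}$. Greedily choose at least $L/(4\Delta^7)$ light edges whose sets $W_f$ are pairwise disjoint.

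In their union, the corresponding graphs $U_f$ are bridges of the set of hubs. They are non-planar, and each has at most $d=4\Delta^4$ attachments. Thin them and let $K$ be their union. Lemma 7 and (1) give (2).

**Case 2: $|R_2|\ge e/6$.** Each $A\in R_2$ is the interior of an $X$-bridge, and this bridge is the planar graph $H_A$. It is not removable, so it has exactly two attachments and becomes non-planar when they are joined. In particular, $|R_2|\le e$.

Thin these bridges and let $K$ be their union. By (1), $\beta(K)=O(e)$. By Lemma 6,
$$e/6\le6e/100+7\,\mathrm{eg}(K),$$
so $\mathrm{eg}(K)\ge e/70$.

**Case 3: neither case applies.** By (3),
$$\mathrm{eg}(M)\ge e/27-e/100\ge e/40.$$
Let $K$ consist of a spanning tree of each part and one edge of $G$ for each edge of $M$. Then $\beta(K)\le e$, and $M$ is a minor of $K$.

The applicable case can be identified, and $K$ constructed, in polynomial time. This proves Theorem 1. ∎

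## 6. Deleting vertices to reach small genus

A graph with $\mathrm{vp}(G)=1$ can have arbitrarily large genus, as $K_{3,n}$ shows. The bound on $\beta(K)$ in Theorem 1 lets us overcome this.

**Proposition 8.** Given $G$ and an integer $k\ge1$, one can compute in polynomial time a vertex set $D$ and an embedding of $G-D$ of Euler genus at most $8ck$. If $\mathrm{vp}(G)\le k$, then $|D|\le8ck$.

*Proof.* Give each vertex residual weight one, and start with $D=\varnothing$. Apply Theorem 1 to $G-D$, and stop if $\gamma\le8ck$.

Otherwise $\mathrm{eg}(K)>8k$. Repeatedly delete vertices of degree at most one from $K$. This changes neither its Euler genus nor its cycle rank. Put $\phi_v=\deg_K(v)-2$ on $V(K)$ and $\phi_v=0$ elsewhere. Then $\phi$ is nonnegative, and it is nonzero because $K$ is non-planar.

Subtract $\lambda\phi$ from the residual weights, where $\lambda$ is the largest value that keeps them nonnegative. Add the vertices of residual weight zero to $D$, and repeat. There are at most $n$ rounds. Each multiplies the common denominator of the weights by at most $n$, so the running time is polynomial.

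Let $S$ be a planarizing set with $|S|\le k$. In any round, adding the edges at $S$ back to the planar graph $K-S$ gives
$$\mathrm{eg}(K)\le2\sum_{v\in S\cap V(K)}\deg_K(v)\le2\phi(S)+4k.$$
Thus $\phi(S)\ge\mathrm{eg}(K)/4$, and
$$\phi(V(G))=2|E(K)|-2|V(K)|\le2\beta(K)\le8c\,\phi(S).$$

Each vertex of $D$ loses total weight one, and each vertex of $S$ loses at most one. Summing over the rounds gives $|D|\le8c|S|$. ∎

## 7. Planarizing an embedded graph

In this section, $G$ is an $n$-vertex graph embedded in a surface of Euler genus $g$.

### 7.1 Clean sets

The mod-2 intersection number of closed curves defines a symmetric bilinear form $\langle\cdot,\cdot\rangle$ on the binary cycle space of $G$. To compute it, contract a spanning forest. Two distinct remaining loops have product one exactly when their ends alternate around a common vertex. A loop has product one with itself exactly when it is one-sided.

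Call a vertex set $S$ *clean* if the form vanishes on the cycle space of $G-S$. Equivalently, each component of a regular neighbourhood of $G-S$ is a sphere with holes. Every clean set is planarizing.

**Lemma 9.** There is a clean set of size at most $\mathrm{vp}(G)+4g$.

*Proof.* It suffices to prove the following by induction on $h\ge1$: a planar graph embedded in a surface of Euler genus $h$ has a clean set of size at most $4h-2$.

Cap the regular neighbourhood of each component with discs. This gives cellular embeddings whose Euler genera sum to at most $h$. Components of genus zero need no deletions, and the claimed bounds for the others sum to at most $4h-2$. So we may assume that the graph is connected and cellularly embedded.

Delete the at most two vertices on a curve given by (F4). Cut along the curve and cap the resulting boundaries. This does not change the regular neighbourhood of the remaining graph.

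If the curve is nonseparating, the Euler genus drops. The total number of deletions is then at most $2+\max\{0,4(h-1)-2\}\le4h-2$.

If it is separating, we obtain two surfaces with positive Euler genera summing to $h$. The total is then at most $2+(4h-4)$. ∎

### 7.2 Rounding

Let $x$ be a positive rational vector on $V(G)$. A *violation* for $x$ is a nonempty list of at most $n^2$ vertex sets such that:

- every listed set $P$ has $x(P)\le1/10$;
- every clean set meets at least a quarter of the listed sets.

**Lemma 10.** Given $x$ with $x(V(G))=\kappa$, one can find in expected polynomial time either a violation or a clean set of size $O(\kappa+g+1)$.

*Proof.* Put $\varepsilon=3^{-31}$, $Z=\{v:x_v>\varepsilon\}$, and $G_0=G-Z$. Then $|Z|\le\kappa/\varepsilon$.

Give each edge $uv$ of $G_0$ length $x_u+x_v\le2\varepsilon$. The vertex set of any walk with at least one edge has $x$-weight at most the length of the walk.

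We describe an improvement procedure. Its input is a set $X\subseteq V(G_0)$ such that $Z\cup X$ is clean. It returns either a violation or a set $X'\subseteq V(G_0)$ such that $Z\cup X'$ is clean and
$$|X'|\le\frac{|X|+g}{2}+\frac{4b\kappa}{\varepsilon}. \tag{4}$$
Starting from $X=V(G_0)$ and repeating $\lceil\log_2n\rceil$ times proves the lemma.

**Step 1: partition the planar remainder.** Apply (F5) to the planar graph $G_0-X$. Let $Y$ consist of the vertices $v$ whose ball of radius $2x_v$ in $G_0-X$ is not contained in one cluster. Then $\mathbb E|Y|\le2b\kappa/\varepsilon$.

Resample until $|Y|\le4b\kappa/\varepsilon$, which takes at most two trials in expectation. Every edge between different clusters has an end in $Y$, namely an end of larger $x$-value.

**Step 2: record how the clusters attach to $X$.** A *neighbour* of a cluster will mean a vertex of $X$ adjacent to it. Discard the clusters with at most one neighbour. Among clusters whose neighbour set is the same pair, retain only one. Retain all clusters with at least three neighbours.

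Let $F_0$ consist of all edges of $G_0[X]$ and one edge from each retained cluster to each of its neighbours. Every edge of $F_0$ has an end in $X$.

We count these edges using (F2) on minors of $G$. There are at most $3(|X|+g)$ edges inside $X$. The retained clusters with two neighbours contract to the edges of a simple graph on $X$, so they contribute at most $6(|X|+g)$ edges. The remaining retained clusters contribute at most $6(|X|+g)$. Thus
$$|F_0|\le15(|X|+g).$$

**Step 3: merge along heavy stars.** We maintain disjoint vertex sets called *groups*. At stage $i$, every group has a rooted spanning tree in which all root paths have length at most
$$r_i=(2\cdot3^i-1)\varepsilon.$$
Initially, the groups are the singletons of $X$ and the retained clusters, with shortest-path trees. Let $F_i$ be the set of edges of $F_0$ that join different groups at stage $i$.

For $i=0,\dots,25$, do the following. Form the simple graph $M_i$ on the groups whose adjacencies come from $F_i$. Weight each edge of $M_i$ by the number of edges of $F_i$ that it represents. Compute a maximum-weight forest of $M_i$.

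*Suppose its weight is less than $|F_i|/4$.* For $f\in F_i$, let $P_f$ be the path consisting of $f$ and the tree paths from its ends to their roots. Its length is at most $2r_i+2\varepsilon<1/10$. We claim that the sets $V(P_f)$ form a violation.

Let $S$ be clean, and let $F'$ consist of those $f$ for which $P_f$ avoids $S$. Within each group, the portions of these paths form a connected set through the root, or are absent. Hence the edges of $M_i$ represented in $F'$ form a minor of the planar graph $G-S$. They split into three forests, so $|F'|<3|F_i|/4$. This proves the claim, and we return the violation.

*Suppose its weight is at least $|F_i|/4$.* Root the components of the forest and split its edges by parity of depth. This gives two forests of stars, one of weight at least $|F_i|/8$.

Merge the groups in each star of that forest. Join their trees by edges of $F_i$, and keep the root of the central group. The new root paths have length at most $3r_i+2\varepsilon=r_{i+1}$. Moreover, $|F_{i+1}|\le\frac78|F_i|$.

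If no violation is returned, then $(7/8)^{26}<1/30$ gives
$$|F_{26}|\le(|X|+g)/2.$$
Let $X'$ consist of $Y$ and one end in $X$ of each edge of $F_{26}$. This set satisfies (4).

**Step 4: the new components have small radius.** We show that each component $Q$ of $G_0-X'$ lies within distance $1/81$ of a single vertex, with distance measured in $G_0$.

A path avoiding $X\cup Y$ stays in one cluster. This settles the case $V(Q)\cap X=\varnothing$.

Otherwise, consider two vertices of $X$ that are consecutive among the $X$-vertices of a path in $Q$. They are adjacent, or they are neighbours of a common cluster. In the second case they are also neighbours of a common retained cluster. The one or two edges of $F_0$ recording this connection are not in $F_{26}$, because none of their ends in $X$ belongs to $X'$. The two vertices therefore lie in the same final group.

It follows that all of $V(Q)\cap X$ lies in one group. Every other vertex of $Q$ belongs to a cluster with a neighbour in $V(Q)\cap X$, and is within distance $3\varepsilon$ of that neighbour. So every vertex of $Q$ is within distance
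$$r_{26}+3\varepsilon\le3^{27}\varepsilon=1/81$$
of the root of this group.

**Step 5: test cleanness.** For each component $Q$, fix shortest paths in $G_0$ from its centre in Step 4 to all its vertices. For an edge $f=uv$ of $Q$, let $C_f$ be the closed walk formed by $f$ and the paths to $u$ and $v$. Its length is at most $2/81+2\varepsilon<1/20$.

Suppose $\langle C_f,C_{f'}\rangle=1$ for two edges $f,f'$ of $G_0-X'$, possibly equal. Then every clean set meets $V(C_f)\cup V(C_{f'})$. This set has weight less than $1/10$, so we return it as a one-element violation.

Otherwise the form vanishes on the span of these walks. Every cycle of $G_0-X'$ is the mod-2 sum of the walks $C_f$ over its edges. Hence $Z\cup X'$ is clean, and we return $X'$. ∎

### 7.3 Finding the fractional solution

**Proposition 11.** Given an embedded graph and a rational $\kappa\ge1$, one can either find a clean set of size $O(\kappa+g)$ or correctly report that no clean set has size at most $\kappa$. The expected time is polynomial in the input length and $\kappa$.

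*Proof.* Start with $x_v=\kappa/n$, and apply Lemma 10. If it returns a clean set, stop.

If it returns a violation, let $a_v\in[0,1]$ be the fraction of the listed sets that contain $v$. Then $\sum_va_vx_v\le1/10$. Multiply each $x_v$ by $1+a_v$, rescale to total weight $\kappa$, and repeat. The rescaling divides by at most
$$1+\frac1{10\kappa}\le \exp\Bigl(\frac1{10\kappa}\Bigr).$$

Suppose $S$ is clean and $|S|\le\kappa$. In each round, $a(S)\ge1/4$. Since $1+t\ge2^t$ for $t\in[0,1]$, the quantity
$$\Phi=\prod_{v\in S}\frac{x_v}{\kappa}$$
grows by a factor of at least $2^{1/4}\exp(-1/10)>\exp(1/14)$.

Initially $\Phi\ge n^{-\kappa}$, and always $\Phi\le1$. Thus at most $14\kappa\ln n$ violations can occur. If more occur, we report that no such $S$ exists.

Up to their common scaling factor, the weights are products of $O(\kappa\log n)$ integers, each at most $2n^2$. Their bit lengths are therefore polynomial. ∎

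### Proof of Theorem 2

If $G$ is planar, return the empty set. Otherwise try $k=1,2,\dots$ in turn:

1. Apply Proposition 8. If $|D|>8ck$, move to the next $k$.
2. We now have an embedding of $G-D$ of Euler genus $g\le8ck$. Apply Proposition 11 with $\kappa=k+4g$.
3. If it returns a clean set $S$, output $D\cup S$. Otherwise move to the next $k$.

Any output is planarizing and has size $O(k)$. When $k=\mathrm{vp}(G)$, Proposition 8 and Lemma 9 guarantee an output. Randomness affects neither feasibility nor the size guarantee, and the expected running time is polynomial. ∎

## 8. Proof of Theorem 3

Let $Q$ be a loopless multigraph with $m$ edges and no isolated vertices, and let $\tau$ be its Min-UnCut value. Bipartiteness is easy to test, so assume $\tau\ge1$. We construct a graph $G$ of maximum degree four whose orientable genus $\mathrm{og}(G)$ satisfies
$$m\tau/2\le\mathrm{og}(G)\le4m\tau. \tag{5}$$

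**Construction.** For each vertex $v$ of $Q$, take a square grid with $3m\deg_Q(v)$ rows and columns. Divide its bottom row into consecutive triples, called *ports*. Assign $m$ consecutive ports to each edge at $v$.

For each edge $uv$ of $Q$, match the corresponding $3m$ bottom vertices of the two grids, preserving left-to-right order. This pairs the ports.

**Upper bound.** Take a 2-colouring of $Q$ with $\tau$ monochromatic edges. Draw each grid in an oriented disc, reflecting the grids of one colour.

For a bichromatic edge, the matching joins two boundary intervals in opposite orders. One orientation-compatible band therefore carries all its edges. For a monochromatic edge, use $3m$ separate bands. Each band increases orientable genus by at most one, so
$$\mathrm{og}(G)\le m+3m\tau\le4m\tau.$$

**Lower bound.** Consider an embedding of $G$ in an oriented surface of genus $h$. Call a subgraph *bad* if its regular neighbourhood has positive genus. There are at most $h$ pairwise vertex-disjoint bad subgraphs.

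A rectangular grid with at least three rows and columns is a subdivision of a 3-connected planar graph. Unless it is bad, its induced rotation system is the standard one or its reflection.

Give each port a sign according to whether the left, upward and right grid edges at its middle vertex occur in clockwise order.

Two paired ports, together with the triples directly above them, form a $4\times3$ grid. If the two signs are equal, this grid is bad. These grids are vertex-disjoint, so at most $h$ pairs of ports have equal signs.

Colour each vertex of $Q$ by a majority sign among its ports. We next bound the number of minority ports.

Within each large grid, number the ports from left to right. Repeatedly couple two ports of opposite signs that are consecutive among those not yet coupled. The couples are noncrossing, and every minority port belongs to one.

For a couple $p<q$, form an arch from three rectangles. Two consist of the three columns of each port, up to row $3(q-p)$. The third joins them along their top three rows. Since the couples are noncrossing, the arches are vertex-disjoint.

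Every arch is bad. Otherwise, each of its rectangles would have the standard or the reflected rotation system. Consecutive rectangles share a $3\times3$ grid, so all three would make the same choice. The two ports would then have equal signs, a contradiction. Hence there are at most $h$ minority ports in total.

For a monochromatic edge of $Q$, each of its $m$ pairs of ports has equal signs or contains a minority port. Our colouring therefore has at most $2h/m$ monochromatic edges. This proves (5).

The colouring can be read from the embedding in polynomial time. If $h\le\alpha\cdot\mathrm{og}(G)$, it has at most $8\alpha\tau$ monochromatic edges. By (5), the same ratio holds for algorithms that only estimate the value. ∎
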